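\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\pack}{\operatorname{pack}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\Env}{\mathsf{Env}}
\numberwithin{equation}{section}
\title{\textbf{Pure Differentially Private Release of Arbitrary Statistics\\ via Iterated Lipschitz Envelopes}}
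\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask what pure $\eps$-differential privacy costs for an \emph{arbitrary} estimation problem over a universe of size $d$, with error measured in an arbitrary metric. We show that every estimator with error $\alpha$ from $n$ records has a private counterpart with error $\alpha\cdot n^{o(1)}$ from
\[
 N=\frac{n^{1+o(1)}\log d}{\eps}
\]
records. If the non-private error decays polynomially in $n$, the private error can be taken to be $\alpha$ itself. The factor $(\log d)/\eps$ is necessary, and the previous general bound was quadratic in $n$. Up to the subpolynomial factor, this extends the Nikolov--Ullman bound, recently proved by Fitzsimons and made efficient by Zou, from linear queries to all statistics.

Behind this is a characterization of pure privacy. For every function from databases to a metric space, the packing lower bound is tight up to subpolynomial factors in the error and in $\eps$, with no dependence on the dimension of the output. The proof alternates an exponential tilt with a Lipschitz envelope, using each envelope as the prior for the next round. The mechanisms are not computationally efficient.
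\end{abstract}

\section{Introduction}

A basic question in private data analysis is how many more records a task needs once its result must be private. For statistical queries under pure privacy, the answer was found this year. Let the records come from the universe $[d]$, and let $q_1,\dots,q_k\colon[d]\to[0,1]$. Without privacy, $n=O(\log(2k)/\alpha^2)$ samples determine all $k$ means to within $\alpha$. Nikolov and Ullman~\cite{NU21} conjectured that
\begin{equation}\label{eq:NU}
 N=O\!\left(\frac{n\log d}{\eps}\right)
\end{equation}
records suffice under pure $\eps$-differential privacy. Fitzsimons~\cite{Fit26} proved the conjecture, and Zou~\cite{Zou26} attained the bound in polynomial time.

Queries do not appear in \eqref{eq:NU}. The bound only compares the private sample size with the non-private one, so it makes sense for densities, regression functions, clusterings, or any other statistic. We ask whether it holds for all of them.

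Formally, an \emph{estimation problem} on $[d]$ consists of a metric space $(M,\rho)$ and a set of pairs $(D,\theta)$, where $D$ is a distribution on $[d]$ and $\theta\in M$ is the target. A randomized estimator $A$ has \emph{error $\alpha$ from $n$ records} if, for every such pair,
\[
 \Prb_{S\sim D^n}\big[\rho(A(S),\theta)\le\alpha\big]\ge 2/3 .
\]
We assume nothing about the metric, the distributions, or the form of $A$. Privacy is required on all inputs.

\begin{definition}[Pure differential privacy~\cite{DMNS06}]
A randomized mechanism $\cM$ is \emph{$\eps$-DP} if $\Prb[\cM(X)\in F]\le e^{\eps}\Prb[\cM(X')\in F]$ for all neighboring databases $X,X'$ and all events $F$. Unless stated otherwise, neighbors differ in one record.
\end{definition}

The standard way to privatize an arbitrary estimator is subsample-and-aggregate~\cite{NRS07}: split the data into blocks of size $n$, run $A$ on each block, and combine the results privately. This is nearly free for a real-valued statistic, and Smith~\cite{Smi11} showed that it preserves optimal rates for asymptotically normal estimators in fixed dimension. For $k$ real-valued estimators, Feldman and Steinke~\cite{FS17} use about $\sqrt k$ blocks under approximate privacy. In a general metric space one can aggregate with the exponential mechanism~\cite{MT07} over the $d^n$ possible outputs of $A$. This takes $n\log d/\eps$ blocks, so
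\begin{equation}\label{eq:old}
 N=O\!\left(\frac{n^2\log d}{\eps}\right).
\end{equation}
We know of no better bound that holds for every estimation problem. Bounds of the form \eqref{eq:NU} were known for particular problems, such as PAC learning~\cite{KLNRS11}.

The main tool for lower bounds under pure privacy is the packing argument~\cite{HT10,BKN10}. If changing $r$ records can move a statistic to many more than $e^{\eps r}$ well-separated values, then no $\eps$-DP mechanism is accurate. For linear queries, a long line of work gives geometric mechanisms that nearly match such bounds in various regimes~\cite{HT10,BDKT12,NTZ13}; see \cite{BBNS19} for a discussion. For general functions, the inverse sensitivity mechanism~\cite{MT07,AD20} and the reductions from robustness to privacy~\cite{AUZ23,HKMN23} give upper bounds that involve the dimension or volume growth of the output space. Selection from a cover~\cite{BKSW19} depends on the size of the cover. These quantities can be far larger than anything a packing argument certifies.

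The two proofs of \eqref{eq:NU} do not close this gap, because both use linearity. Fitzsimons applies a Lipschitz envelope to a multiplicative-weights transcript and bounds its mass by a Maurey argument. Zou uses the bounded log-curvature of a softmax whose scores are linear in the histogram.

\textbf{Our Contribution.} We reduce the exponent of $n$ in \eqref{eq:old} from $2$ to the optimal $1+o(1)$, for every estimation problem, at a subpolynomial cost in accuracy. We derive this from a more general result: up to subpolynomial factors, packing is the only obstruction to pure privacy.

\subsection{Our Results}

\begin{theorem}[Every estimator can be made private]\label{thm:est}
Suppose an estimation problem on $[d]$, $d\ge2$, has an estimator with error $\alpha>0$ from $n$ records. Let $0<\eps\le1$ and $0<\beta<1/2$, and let $L\ge2$ and $J\ge1$ be integers with $L^J\ge n$. Then there is an $\eps$-DP estimator that uses
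\[
 N=O\!\left(\frac{n\,\big(2^J\log d+\log(1/\beta)\big)}{\eps}\right)
\]
records and, for every pair $(D,\theta)$, outputs a point within $11LJ\alpha$ of $\theta$ with probability at least $1-\beta$. The implied constant is universal.
\end{theorem}

Taking $L=2^J$ with $J\approx\sqrt{\log_2 n}$ makes both $2^J$ and $LJ$ at most $2^{O(\sqrt{\log n})}$. Taking $L=\lceil2^{1/\gamma}\rceil$ for a constant $\gamma>0$ gives error $O_\gamma(\alpha\log n)$ from $O(n^{1+\gamma}\log(d/\beta)/\eps)$ records. The theorem also covers continuous data: if the estimator reads only a fixed $b$-bit quantization of each record, take $d=2^b$.

For problems with a polynomial rate of convergence, the loss in accuracy can be absorbed into the sample size.

\begin{corollary}[Polynomial rates]\label{cor:rate}
Fix $c>0$. Suppose that for some $n_0\ge2$ and every $n\ge n_0$ there is an estimator with error $\alpha(n_0/n)^c$ from $n$ records. Then an $\eps$-DP estimator attains error $\alpha$ with probability $1-\beta$ from
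\[
 N=n_0\cdot2^{O_c(\sqrt{\log n_0})}\cdot\frac{\log(d/\beta)}{\eps}
\]
records.
\end{corollary}

So for fixed $\eps$ and $\log d=n^{o(1)}$, pure privacy never worsens the exponent of a polynomial rate. One instance is query release in which each query reads many records at once.

\begin{corollary}[Nonlinear query release]\label{cor:query}
Let $\phi_1,\dots,\phi_k\colon[d]^m\to[0,1]$ be arbitrary and let $0<\alpha\le1$. For every distribution $D$, the $k$ values $\mathbb E_{S\sim D^m}\phi_i(S)$ can be released under $\eps$-DP, all to within $\alpha$ with probability $1-\beta$, from
\[
 N=\left(\frac{m\log(2k)}{\alpha^2}\right)^{1+o(1)}\frac{\log(d/\beta)}{\eps}
\]
samples of $D$.
\end{corollary}

Treating each $m$-tuple as one record and applying \cite{Fit26,Zou26} gives a factor $m^2$ here. Even under approximate privacy, multiplicative weights~\cite{HR10} on tuples gives $m^{3/2}$.

The sample size in Theorem~\ref{thm:est} is nearly optimal, whatever factor is lost in accuracy.

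\begin{proposition}[Lower bound]\label{prop:lower}
For $d\ge16n$ there is an estimation problem on $[d]$, in the discrete metric, that has an estimator with error $0$ from $2n$ records, while every $\eps$-DP estimator with error less than $1$ needs $\Omega(n\log(d/n)/\eps)$ records.
\end{proposition}

\begin{table}[h]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Method & Statistics covered & Records & Error\\
\midrule
Subsample and select \cite{NRS07,MT07} & all & $n^2\log d/\eps$ & $O(\alpha)$\\
Envelope, input smoothing \cite{Fit26,Zou26} & linear, $n=\log(2k)/\alpha^2$ & $n\log d/\eps$ & $O(\alpha)$\\
Theorem~\ref{thm:est} & all & $n^{1+\gamma}\log d/\eps$ & $O_\gamma(\alpha\log n)$\\
Corollary~\ref{cor:rate} & all with a polynomial rate & $n^{1+o(1)}\log d/\eps$ & $\alpha$\\
\bottomrule
\end{tabular}
\caption{Pure-private counterparts of an estimator with error $\alpha$ from $n$ records, at constant failure probability. Constant factors are omitted.}
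\end{table}

\paragraph{Packing is the only obstruction.}
Our second theorem concerns worst-case inputs and any notion of adjacency, such as record, edge, node or user level. Let $\cX$ be a possibly infinite graph of databases, with path distance $h$ and diameter at most $N$. Let $\cG\subseteq\cX$ be the nonempty set of inputs on which accuracy is required, and let $f\colon\cG\to M$ be any function. For $X\in\cG$, let $P_a(X,r)$ be the largest number of points of
\[
 \{f(X'):X'\in\cG,\ h(X,X')\le r\}
\]
that are pairwise more than $a$ apart. The \emph{packing rate} of $f$ is
\[
 \kappa(\alpha)=\sup_{X\in\cG}\ \sup_{r\in\{1,2,\dots\}}\frac{\log P_{2\alpha}(X,r)}{r}.
\]
Put $\pack(\eps)=\inf\{\alpha>0:\kappa(\alpha)\le\eps\}$. Let $\opt(\eps)$ be the infimum of the $\alpha$ for which some $\eps$-DP mechanism on $\cX$ is within $\alpha$ of $f(X)$ with probability at least $2/3$, for every $X\in\cG$.

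\begin{theorem}[Packing characterizes pure privacy]\label{thm:pack}
For every such $f$ and every $\eps>0$,
\[
 \pack(3\eps)\ \le\ \opt(\eps)\ \le\ K\cdot\pack(\eps/K),
 \qquad K=2^{O(\sqrt{\log(2+\eps N)})}.
\]
More precisely, suppose $\kappa(\alpha)\le\kappa$ with $\alpha,\kappa>0$. Let $0<\beta<1$, and let $L\ge2$ and $J\ge1$ be integers with $L^J\ge\kappa N$. Then there is a $\kappa\big(36\cdot2^J+4\log(3/\beta)\big)$-DP mechanism that has error at most $10LJ\alpha$ with probability at least $1-\beta$ on every $X\in\cG$.
\end{theorem}

The left inequality is the classical packing bound. The right one is new. Its factor $K$ depends on neither the universe nor the output space.

\paragraph{What remains open.}
Our mechanisms enumerate databases, and they lose a subpolynomial factor. For linear queries they therefore do not replace Zou's algorithm, which is efficient and has no such loss. We do not know whether $K$ can be made polylogarithmic.

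A constant should not be expected. For the prefix sums of $N$ bits, $\pack(\eps)=O(\log N/\eps)$, because after $r$ changes their displacement is within $\alpha$ of a staircase with at most $r/\alpha$ steps of height $\alpha$. Yet the optimal expected error for constant $\eps$ is $\Theta(\log^2N)$~\cite{BDL26,HL26}.

\section{Technical Overview}

\subsection{Envelopes and Their Mass}

Suppose each $X\in\cG$ has a nonnegative vector $p_X$ on a finite output set, with mass at least $1$ and supported near $f(X)$. Its Lipschitz envelope is
\[
 v_X(y)=\sup_{X'\in\cG}e^{-\sigma h(X,X')}\,p_{X'}(y).
\]
Sampling in proportion to $v_X$ is always $2\sigma$-DP. This is the device of Fitzsimons~\cite{Fit26}; a lower envelope was used earlier to extend private algorithms~\cite{BCSZ18}. Accuracy depends on how much mass the envelope imports from other databases, which is governed by
\[
 W(X,r)=\sum_y\ \sup_{X'\in\cG:\ h(X,X')\le r}p_{X'}(y).
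\]
If distinct values of $f$ are far apart, we can let $p_X$ be the point mass at $f(X)$. Then $W$ is a packing number, the envelope is the inverse sensitivity mechanism, and the packing bound is attained.

\subsection{The Overlap Barrier}

In general, many values of $f$ are distinct but close, and each adds a unit to $W$ although the packing number counts them once. Rounding to a net does not help. In high dimension, a set of small diameter can meet exponentially many cells of the net. If the net has $e^E$ points, all we know is that $W\le e^E$. For an estimator, $E\approx n\log d$, which leads to \eqref{eq:old}.

\subsection{Trading Accuracy for Mass}

Let $a$ be the scale of the net. Replace the point mass by the tilted distribution
\[
 p_X(y)\propto e^{-\lambda\rho(y,f(X))},\qquad \lambda\approx\frac{E}{La}.
\]
It is concentrated within $O(La)$ of $f(X)$. Two databases whose values are within $a$ now have distributions within a factor $e^{O(E/L)}$ of each other, so
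\[
 \log W(X,r)\lesssim\kappa r+E/L .
\]
This exchange of radius for boundary is familiar from region growing~\cite{LR99}. On its own it is too weak, since removing the term $E/L$ would multiply the error by $E$.

\subsection{The Envelope as a New Prior}

The tilt used only two facts about the counting measure on the net: it has mass at least $1$ near $f(X)$, and total mass at most $e^E$. The envelope of the tilted distributions has the same two properties, with $E$ replaced by roughly $E/L$. We may therefore tilt \emph{it}, take the envelope again, and repeat.

The new prior depends on the database, but it is never sampled or released, and its logarithm is Lipschitz in $X$. It appears in both the numerator and the normalizer of the next tilt, so its Lipschitz constant doubles in each round. The same factor of two arises when a private algorithm is repeated to boost its success probability~\cite{LT19}.

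After $J$ rounds, the term $E$ has shrunk to $E/L^J$. The error has grown only additively, to $O(LJa)$, and the privacy parameter has grown by a factor $2^J$. We sample once, at the end.

\subsection{Estimators Have a Small Packing Rate}

Split the data into $B$ blocks, and let $f(X)$ be a point close to most of the block estimates. Changing $r$ records may affect every block, but most blocks receive only about $r/B$ changes. A single block with that many changes has only $d^{O(r/B)}$ possible histograms, and its estimate locates the new value of $f$. The packing rate is thus $O((\log d)/B)$, regardless of $n$. This is why about $(\log d)/\eps$ blocks suffice.

\section{Preliminaries}

Logarithms are natural unless a base is shown. Estimators use finitely many random bits, so no questions of measurability arise. A set is \emph{$a$-separated} if its points are pairwise more than $a$ apart. A maximal $a$-separated subset of a set $T$ contains a point within $a$ of every point of $T$.

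\subsection{Basics of Differential Privacy}

Applying the definition along a shortest path gives \emph{group privacy}: an $\eps$-DP mechanism satisfies $\Prb[\cM(X)\in F]\le e^{\eps h(X,X')}\Prb[\cM(X')\in F]$. We also use the argument behind the exponential mechanism.

\begin{lemma}[Normalization~\cite{MT07}]\label{lem:norm}
Let $Y$ be finite, and let $v_X\colon Y\to[0,\infty)$ be nonzero for each $X\in\cX$. Suppose $v_X(y)\le e^{\eta}v_{X'}(y)$ for all neighbors $X,X'$ and all $y$. Then sampling $y$ in proportion to $v_X(y)$ is $2\eta$-DP.
\end{lemma}
\begin{proof}
The weight of $y$ and the total weight each change by a factor of at most $e^\eta$.
\end{proof}

\subsection{Regular Functions}

Both theorems follow from one construction, which needs the following conditions.

\begin{definition}\label{def:reg}
Let $a,R>0$ and $G,E\ge1$. The function $f\colon\cG\to M$ is \emph{$(a,R,G,E)$-regular} if:
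\begin{enumerate}[label=(R\arabic*)]
\item $\rho(f(X),f(X'))\le a$ whenever $X,X'\in\cG$ and $h(X,X')\le R$;
\item $P_a(X,iR)\le e^{Gi}$ for every $X\in\cG$ and every integer $i\ge1$;
\item every $a$-separated subset of $f(\cG)$ has at most $e^E$ points.
\end{enumerate}
\end{definition}

\section{Tilting and Enveloping}\label{sec:core}

Throughout this section, fix an $(a,R,G,E_0)$-regular function $f$ and an integer $L\ge2$. Let $Y$ be a maximal $a$-separated subset of $f(\cG)$, which is finite by (R3). Write $\Delta(X,X')=h(X,X')/R$.

\begin{definition}\label{def:family}
Let $s,t\ge0$ and $E\ge1$. An \emph{$(s,E,t)$-family} assigns a function $u_X\colon Y\to[0,\infty)$ to every $X\in\cX$, such that:
\begin{enumerate}[label=(F\arabic*)]
\item $u_X(y)\le e^{s\Delta(X,X')}u_{X'}(y)$ for all $X,X'\in\cX$ and $y\in Y$;
\item $\sum_{y:\,\rho(y,f(X))\le t}u_X(y)\ge1$ for all $X\in\cG$;
\item $\sum_{y\in Y}u_X(y)\le e^E$ for all $X\in\cG$.
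\end{enumerate}
\end{definition}

By (R3) and the maximality of $Y$, the constant weights $u_X(y)=1$ form a $(0,E_0,a)$-family.

\subsection{The Tilt}

Let $u$ be an $(s,E,t)$-family, and set
\[
 \lambda=\frac{E+1}{4La},\qquad t'=t+4La .
\]
For $X\in\cG$ and $z\in M$, define a probability distribution on $Y$ by
\begin{equation}\label{eq:pi}
 \pi_{X,z}(y)=\frac{u_X(y)\,e^{-\lambda\rho(y,z)}}{\sum_{y'\in Y}u_X(y')\,e^{-\lambda\rho(y',z)}} .
\end{equation}
The denominator is positive by (F2). Define $p=\Tilt(u)$ by
\[
 p_X(y)=2\,\pi_{X,f(X)}(y)\cdot\mathbf 1\big[\rho(y,f(X))\le t'\big],\qquad X\in\cG .
\]

\begin{lemma}[Mass of the tilt]\label{lem:tilt}
For every $X\in\cG$ and every integer $i\ge1$,
\begin{align}
 \sum_{y\in Y}p_X(y)&\ge1,\label{eq:own}\\
 \sum_{y\in Y}\ \sup_{X'\in\cG:\ \Delta(X,X')\le i}p_{X'}(y)&\le2\exp\!\big((2s+G)\,i+E/L\big).\label{eq:local}
\end{align}
\end{lemma}

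\begin{proof}
Take $z=f(X)$ in \eqref{eq:pi}. The denominator is at least $e^{-\lambda t}$ by (F2). By (F3), the numerators with $\rho(y,z)>t'$ sum to at most $e^{E-\lambda t'}$. These points therefore have probability at most
\[
 e^{E-\lambda(t'-t)}=e^{-1}
\]
under $\pi_{X,f(X)}$. Hence $\sum_yp_X(y)\ge2(1-e^{-1})\ge1$, which is \eqref{eq:own}.

For \eqref{eq:local}, let $Z$ be a maximal $a$-separated subset of $\{f(X'):X'\in\cG,\ \Delta(X,X')\le i\}$. By (R2), $|Z|\le e^{Gi}$. Take any $X'\in\cG$ with $\Delta(X,X')\le i$, and choose $z\in Z$ within $a$ of $f(X')$. By (F1) in both directions and the triangle inequality, for every $y$ the two numbers
\[
 u_{X'}(y)\,e^{-\lambda\rho(y,f(X'))}\qquad\text{and}\qquad u_X(y)\,e^{-\lambda\rho(y,z)}
\]
are within a factor $e^{si+\lambda a}$ of each other. So are their sums over $y$. It follows that
\[
 p_{X'}(y)\le2\pi_{X',f(X')}(y)\le2e^{2si+2\lambda a}\,\pi_{X,z}(y)\le2e^{2si+2\lambda a}\sum_{z'\in Z}\pi_{X,z'}(y).
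\]
The last expression does not depend on $X'$. Each $\pi_{X,z'}$ has total mass $1$, so taking the supremum over $X'$ and summing over $y$ gives at most $2e^{2si+2\lambda a+Gi}$. Finally, $2\lambda a=(E+1)/(2L)\le E/L$ because $E\ge1$.
\end{proof}

\subsection{The Envelope}

With $u$, $p$ and $t'$ as above, and $\sigma>0$, define $v=\Env_\sigma(p)$ by
\[
 v_X(y)=\sup_{X'\in\cG}e^{-\sigma\Delta(X,X')}\,p_{X'}(y),\qquad X\in\cX .
\]
These weights are at most $2$. No $v_X$ is identically zero, by \eqref{eq:own} and because $\cX$ has finite diameter.

\begin{lemma}[Mass of the envelope]\label{lem:env}
The weights $v$ satisfy (F1) with parameter $\sigma$ and (F2) with parameter $t'$. In addition:
\begin{enumerate}[label=(\roman*)]
\item If $\sigma=2s+3G$, then $v$ is a $(\sigma,\ E/L+\sigma,\ t')$-family.
\item If $0<\beta<1$ and $\sigma\ge4s+2G+E/L+\log(3/\beta)$, then for every $X\in\cG$,
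\[
 \sum_{y:\ \rho(y,f(X))>t'+a}v_X(y)\le\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Property (F1) follows from the triangle inequality for $\Delta$. For $X\in\cG$ we have $v_X\ge p_X$, and $p_X$ is supported within $t'$ of $f(X)$. So \eqref{eq:own} gives (F2).

Fix $X\in\cG$. Sort the databases $X'\in\cG$ into shells. Shell $1$ is given by $\Delta(X,X')\le1$, and shell $i\ge2$ by $i-1<\Delta(X,X')\le i$. The supremum defining $v_X(y)$ is at most the sum of the suprema over the shells. By \eqref{eq:local}, shell $i$ contributes total mass at most
\begin{equation}\label{eq:shell}
 2\exp\!\big(-\sigma(i-1)+(2s+G)\,i+E/L\big).
\end{equation}

(i) With $\sigma=2s+3G$, the bound \eqref{eq:shell} equals $2e^{\sigma+E/L}e^{-2Gi}$. Since $G\ge1$,
\[
 \sum_yv_X(y)\le2e^{\sigma+E/L}\sum_{i\ge1}e^{-2i}\le e^{\sigma+E/L}.
\]
This is (F3).

(ii) Let $\rho(y,f(X))>t'+a$. If $X'$ lies in shell $1$, then $\rho(f(X),f(X'))\le a$ by (R1). Thus $\rho(y,f(X'))>t'$, and $p_{X'}(y)=0$. So only the shells $i\ge2$ contribute to such $y$. For these shells $i\le2(i-1)$ and $1\le i-1$, so \eqref{eq:shell} is at most
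\[
 2\exp\!\big(-(i-1)(\sigma-4s-2G-E/L)\big)\le2(\beta/3)^{i-1}.
\]
The sum over $i\ge2$ is $2\beta/(3-\beta)\le\beta$.
\end{proof}

\section{The Private Release Algorithm}\label{sec:alg}

Algorithm~\ref{alg:main} applies part (i) of Lemma~\ref{lem:env} for $J-1$ rounds and part (ii) once. It builds weights for all databases from public information, and reads its input only in the last line.

\begin{algorithm}[h]
\caption{Pure-private release via iterated envelopes}\label{alg:main}
\begin{algorithmic}[1]
\Require $X\in\cX$; a public $(a,R,G,E_0)$-regular function $f$; integers $L\ge2$, $J\ge1$; $0<\beta<1$.
\State Let $Y$ be a maximal $a$-separated subset of $f(\cG)$. Set $u^{(0)}\equiv1$, $s_0=0$ and $t_0=a$.
\For{$j=1,\dots,J-1$}
\State Set $s_j=2s_{j-1}+3G$, \ $E_j=E_{j-1}/L+s_j$, \ $t_j=t_{j-1}+4La$.
\State Set $u^{(j)}=\Env_{s_j}(\Tilt(u^{(j-1)}))$, tilting with the parameters $E_{j-1},t_{j-1}$.
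\EndFor
\State Set $\sigma=8\cdot2^JG+E_0/L^J+\log(3/\beta)$.
\State Set $v=\Env_\sigma(\Tilt(u^{(J-1)}))$, tilting with the parameters $E_{J-1},t_{J-1}$.
\State Return $y\in Y$ with probability proportional to $v_X(y)$.
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:env}(i) and induction, each $u^{(j)}$ is an $(s_j,E_j,t_j)$-family. The recurrences give
\begin{equation}\label{eq:params}
 s_j=3G(2^j-1),\qquad E_j\le E_0/L^j+2s_j,\qquad t_j=a+4Laj .
\end{equation}
For the middle bound, the inductive step is $E_j\le E_0/L^j+2s_{j-1}/L+s_j$, and $2s_{j-1}/L\le s_j$.

\subsection{Privacy Analysis}

\begin{proposition}[Privacy]\label{prop:priv}
Algorithm~\ref{alg:main} is $\eps$-DP on all of $\cX$, with
\[
 \eps=\frac2R\Big(8\cdot2^JG+E_0/L^J+\log(3/\beta)\Big).
\]
\end{proposition}
\begin{proof}
Neighbors have $\Delta=1/R$, and $v$ satisfies (F1) with parameter $\sigma$. Apply Lemma~\ref{lem:norm} with $\eta=\sigma/R$.
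\end{proof}

\subsection{Accuracy Analysis}

\begin{proposition}[Accuracy]\label{prop:acc}
On every $X\in\cG$, the output of Algorithm~\ref{alg:main} is within $5LJa$ of $f(X)$ with probability at least $1-\beta$.
\end{proposition}
\begin{proof}
By \eqref{eq:params} and $L\ge2$,
\[
 4s_{J-1}+2G+E_{J-1}/L\le5s_{J-1}+2G+E_0/L^J\le8\cdot2^JG+E_0/L^J .
\]
So $\sigma$ meets the hypothesis of Lemma~\ref{lem:env}(ii) for the family $u^{(J-1)}$. The points farther from $f(X)$ than
\[
 t_{J-1}+4La+a=(4LJ+2)a\le5LJa
\]
therefore have weight at most $\beta$. The total weight is at least $1$ by (F2).
\end{proof}

\subsection{Proof of the Packing Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
\emph{The lower bound.} We recall the packing argument~\cite{HT10,BKN10}. Suppose an $\eps$-DP mechanism has error $\alpha$ with probability $2/3$ on $\cG$. Take $P\ge2$ databases of $\cG$ within distance $r$ of $X$ whose values are $2\alpha$-separated. The closed balls of radius $\alpha$ around these values are disjoint. By group privacy, each has probability at least $\frac23e^{-\eps r}$ on input $X$. Hence
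\[
 \eps r\ge\log(2P/3)\ge\tfrac13\log P .
\]
So $\kappa(\alpha)\le3\eps$, which proves $\pack(3\eps)\le\opt(\eps)$.

\emph{The upper bound.} Suppose $\kappa(\alpha)\le\kappa$. Then $P_{2\alpha}(X,r)\le e^{\kappa r}$ for every real $r\ge0$, since distances are integers and $P_{2\alpha}(X,0)=1$. We check that $f$ is regular with
\[
 a=2\alpha,\qquad R=\frac1{2\kappa},\qquad G=1,\qquad E_0=\max\{1,\kappa N\}.
\]
Condition (R1) holds because $P_a(X,R)\le e^{1/2}<2$. Condition (R2) holds because $P_a(X,iR)\le e^{i/2}$. Condition (R3) holds because all of $\cG$ lies within distance $N$ of any $X\in\cG$.

If $L^J\ge\kappa N$, then $E_0/L^J\le1$. Propositions~\ref{prop:priv} and~\ref{prop:acc} give error $10LJ\alpha$ and privacy parameter at most
\[
 4\kappa\big(8\cdot2^J+1+\log(3/\beta)\big)\le\kappa\big(36\cdot2^J+4\log(3/\beta)\big).
\]
This is the precise form of the theorem. For $\beta=1/3$ the privacy parameter is at most $41\cdot2^J\kappa$.

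Now put $J=\lceil\sqrt{\log_2(2+\eps N)}\rceil$, $L=2^J$, $K=41J2^J$ and $\kappa=\eps/K$. Then $L^J\ge\kappa N$. The packing rate is nonincreasing, so every $\alpha>\pack(\eps/K)$ has $\kappa(\alpha)\le\kappa$. The resulting mechanism is $\eps$-DP and has error $10LJ\alpha\le K\alpha$.
\end{proof}

\begin{remark}[Locality]
Given $\alpha$ and $\kappa$, we may restrict $f$ to the databases $X$ that satisfy $P_{2\alpha}(X,r)\le e^{\kappa r}$ for all $r$. The theorem then gives one mechanism that is accurate on all of them, however badly $f$ behaves elsewhere.
\end{remark}

\section{Private Counterparts of Estimators}\label{sec:est}

\subsection{The Block Consensus Is Regular}

Let $A$ have error $\alpha$ from $n$ records. Take $N=Bn$ and $\cX=[d]^N$ with the Hamming distance, and split each $X\in\cX$ into blocks $X_1,\dots,X_B$ of size $n$.

For each block $b$, independently and without looking at the data, draw coins for $A$ and a uniform permutation of $[n]$. Let $A_b$ sort its input, apply this permutation, and run $A$ with these coins. Once the choices are fixed, $A_b$ is a deterministic function of the histogram of its input. When $X\sim D^N$, the values $A_b(X_b)$ are independent, and each is distributed as $A(S)$ with $S\sim D^n$.

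Say that block $b$ of $X$ \emph{supports} $z\in M$ if $\rho(A_b(X_b),z)\le\alpha$. Let $\cG$ be the set of databases for which some point is supported by at least $3B/5$ blocks. For $X\in\cG$, let $f(X)$ be one such point. This is the consensus used in subsample-and-aggregate~\cite{NRS07}.

\begin{lemma}\label{lem:block}
For every choice of coins and permutations for which $\cG$ is nonempty, $f$ is $(2\alpha,\ B/10,\ 3\log d,\ 2n\log d)$-regular.
\end{lemma}

\begin{proof}
(R1) Let $X,X'\in\cG$ with $h(X,X')\le B/10$. At least $B/5$ indices $b$ are such that block $b$ of $X$ supports $f(X)$ and block $b$ of $X'$ supports $f(X')$. At most $B/10$ blocks differ, so one such index has $X_b=X'_b$. Both $f(X)$ and $f(X')$ are then within $\alpha$ of $A_b(X_b)$.

(R2) Let $X^1,\dots,X^P\in\cG$ be within distance $iB/10$ of $X$ and have $2\alpha$-separated values. Call an index $b$ \emph{useful} for $\ell$ if block $b$ of $X^\ell$ supports $f(X^\ell)$ and differs from $X_b$ in at most $i$ records. Fewer than $B/10$ blocks of $X^\ell$ differ from those of $X$ in more than $i$ records. So at least $B/2$ indices are useful for each $\ell$. By averaging, one index $b$ is useful for at least $P/2$ values of $\ell$.

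For these $\ell$, the points $A_b(X^\ell_b)$ are distinct, because they lie within $\alpha$ of $2\alpha$-separated points. So the blocks $X^\ell_b$ have distinct histograms. Each arises from the histogram of $X_b$ by exactly $i$ replacements, if we allow replacing an element by itself. A replacement is described by a pair in $[d]^2$. Hence $P\le2d^{2i}\le d^{3i}$.

(R3) Let $X^1,\dots,X^P\in\cG$ have $2\alpha$-separated values. By averaging, there is an index $b$ such that block $b$ of $X^\ell$ supports $f(X^\ell)$ for at least $P/2$ values of $\ell$. As before, these blocks are distinct. Hence $P\le2d^n\le d^{2n}$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Set
\[
 B=\left\lceil\frac{500\cdot2^J\log d+120\log(6/\beta)}{\eps}\right\rceil .
\]
Draw the coins and permutations, and run Algorithm~\ref{alg:main} on the function $f$ of Lemma~\ref{lem:block}, with failure parameter $\beta/2$. If $\cG$ is empty, output a fixed point of $M$.

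\emph{Privacy.} Since $L^J\ge n$, we have $E_0/L^J\le2\log d$. By Proposition~\ref{prop:priv}, for each fixed choice of coins and permutations the privacy parameter is at most
\[
 \frac{20}{B}\Big(24\cdot2^J\log d+2\log d+\log(6/\beta)\Big)\le\eps .
\]
These choices are independent of the data, so the whole estimator is $\eps$-DP.

\emph{Accuracy.} Fix a pair $(D,\theta)$ and let $X\sim D^N$. The blocks support $\theta$ independently, each with probability at least $2/3$. By Hoeffding's inequality, fewer than $3B/5$ of them do so with probability at most $e^{-2B/225}\le\beta/2$.

Otherwise $X\in\cG$, and some block supports both $\theta$ and $f(X)$. Thus $\rho(f(X),\theta)\le2\alpha$. By Proposition~\ref{prop:acc}, the output is within $10LJ\alpha$ of $f(X)$ except with probability $\beta/2$. The total error is at most $(10LJ+2)\alpha\le11LJ\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
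Choose an integer $\ell\ge1$, depending only on $c$, with $2^{c\ell-2}\ge11(\ell+1)$. Put
\[
 w=\lceil\sqrt{\log_2n_0}\rceil,\qquad L=2^w,\qquad n=n_0L^\ell,\qquad J=w+\ell .
\]
Then $L^J=2^{w^2}L^\ell\ge n$ and $J\le(\ell+1)L$. The estimator on $n$ records has error $\alpha L^{-c\ell}$. Theorem~\ref{thm:est} therefore gives error at most
\[
 11LJ\,\alpha L^{-c\ell}\le11(\ell+1)L^{2-c\ell}\alpha\le\alpha .
\]
The number of records is $O(n2^J\log(d/\beta)/\eps)$, and $n2^J=n_0\,2^{w(\ell+1)+\ell}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:query}]
Let $M=\mathbb R^k$ with the maximum norm. Given $n\ge m$ samples, average each $\phi_i$ over $\lfloor n/m\rfloor\ge n/(2m)$ disjoint tuples. By Hoeffding's inequality and a union bound, the error is at most $\sqrt{m\log(6k)/n}$ with probability at least $2/3$. Apply Corollary~\ref{cor:rate} with $c=1/2$ and $n_0=\lceil m\log(6k)/\alpha^2\rceil$.
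\end{proof}

\subsection{The Lower Bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
This is a standard packing construction. Let $q=\lfloor d/n\rfloor\ge16$, and identify $[n]\times[q]$ with a subset of $[d]$. At most $2^nq^{n/2}$ words of $[q]^n$ agree with a given word in at least $n/2$ positions. A greedy choice therefore gives a code $\mathcal C\subseteq[q]^n$ in which distinct words agree in fewer than $n/2$ positions, with
\[
 |\mathcal C|\ge q^{n/2}/2^n\ge q^{n/4}\ge2 .
\]
For $x\in\mathcal C$, let $D_x$ be uniform on $\{(j,x_j):j\in[n]\}$, and let the target be $x$.

With $2n$ samples, the expected number of unseen positions is at most $ne^{-2}$. By Markov's inequality, at least $n/2$ positions are seen with probability at least $1-2e^{-2}>2/3$. These positions determine $x$.

Now suppose an $\eps$-DP estimator recovers $x$ from $N$ records with probability $2/3$. Any two databases are at distance at most $N$. So on any fixed database, the estimator outputs each $x\in\mathcal C$ with probability at least $\frac23e^{-\eps N}$. Hence
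\[
 \eps N\ge\log(2|\mathcal C|/3)\ge\tfrac13\log|\mathcal C|\ge\tfrac{n}{12}\log q .\qedhere
\]
\end{proof}

\end{document}
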